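# Quasi-polynomial approximation schemes for edge- and vertex-connectivity network design in minor-free graphs, without edge duplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give deterministic $(1+\epsilon)$-approximation algorithms, running in quasi-polynomial time, for edge-connectivity and vertex-connectivity survivable network design in graphs that exclude a fixed minor. The demand pairs are arbitrary, edges and vertices have arbitrary nonnegative costs, and each edge can be bought only once. The largest requirement may be any constant for vertex connectivity and polylogarithmic for edge connectivity.

## 1 Introduction

An instance of *survivable network design* consists of an undirected graph $G$, nonnegative costs on its edges and vertices, and *demands* $(s,t,r)$ with $1\le r\le k$. The edge-connectivity problem (EC-SNDP) asks for a cheapest subgraph that has $r$ edge-disjoint $s$–$t$ paths for every demand. In the vertex-connectivity problem (VC-SNDP), the paths must be internally vertex-disjoint. Steiner forest is the case $k=1$. Requiring $k$ paths for all pairs gives the spanning problems $k$-ECSS and $k$-VCSS.

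In general graphs with edge costs, Jain [18] gives a 2-approximation for EC-SNDP, and Chuzhoy and Khanna [12] give an $O(k^3\log n)$-approximation for VC-SNDP. Belgi and Nutov [5] recently obtained a constant ratio for $k$-VCSS. The spanning problems are APX-hard already for $k=2$ [15]. In minor-free graphs with vertex costs, Chekuri, Ene and Vakilian [11] give an $O(k)$-approximation for EC-SNDP.

A *polynomial-time approximation scheme* (PTAS) achieves ratio $1+\epsilon$ in polynomial time for every fixed $\epsilon>0$. A *quasi-polynomial* scheme (QPTAS) may take time $2^{\mathrm{polylog}(n)}$. Two lines of work give such schemes in planar graphs.

The first concerns spanning subgraphs. With unit costs, Czumaj et al. [14] give PTASes for $k=2$ and Zheng [24] for $k=3$. Neuwohner, Traub and Zenklusen [22] handle every $k$ when the ratio between edge costs is bounded. With arbitrary edge costs, there is a PTAS for 2-ECSS [7] and a QPTAS for 2-VCSS [6].

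The second allows vertices without requirements. Steiner tree [9] and Steiner forest [4] have PTASes, and Cohen-Addad [13] gives a QPTAS for Steiner tree in minor-free graphs. Borradaile and Klein [8] handle $k=2$, and Borradaile and Zheng [10] handle $k=3$, for requirements of the form $\min(r_s,r_t)$. These last two schemes may buy several copies of an edge, a relaxation that does not help with vertex connectivity.

To our knowledge, no approximation scheme was known without this relaxation, even for two-connecting a given set of terminals in a planar graph in quasi-polynomial time. We give schemes for the general problems in every proper minor-closed class. Below, $n$ is the number of vertices plus edges of $G$, and we omit the polynomial time needed to read and round the costs.

**Theorem 1.** *EC-SNDP with edge and vertex costs in $K_h$-minor-free graphs has a deterministic $(1+\epsilon)$-approximation algorithm with running time $\exp\big((hk\epsilon^{-1}\log n)^{O(1)}\big)$.*

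**Theorem 2.** *VC-SNDP with edge and vertex costs in $K_h$-minor-free graphs has a deterministic $(1+\epsilon)$-approximation algorithm with running time $\exp\big((hk\epsilon^{-1}\log n)^{O(k)}\big)$.*

Hence, for fixed $h$ and $k$, neither problem is APX-hard unless NP has quasi-polynomial algorithms. The proof of Theorem 2 also covers element connectivity and capacitated network design with requirements at most $k$. We do not obtain polynomial running time.

Throughout, $h\ge4$ and $1/\epsilon$ is an integer. Parallel edges are allowed.

### 1.1 The approach

Planar schemes in Klein's framework [19] buy a cheap connected subgraph and contract it. This is unsound for higher connectivity, because a small cut can pass through the contracted part. Zheng [24] and Neuwohner et al. [22] instead buy all edges in several consecutive layers and let the slices overlap. That requires a planar embedding and a graph whose total cost is comparable to the optimum. We keep the overlapping slices and replace the layers.

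**Slicing step.** We buy $m=O(k\log n)$ cheap sets $Z^1,\dots,Z^m$, each with few components. Any $k-1$ vertices miss one of them. So a solution containing these sets is feasible provided that it is feasible after contracting $Z^j$, for each $j$ separately. After we guess a few solution vertices and discard some unused ones, each $Z^j$ separates the graph. The main point is that the $m$ separations can be made to agree outside a set on which the optimum spends little. One pair of overlapping slices then serves all of them.

**Representative step.** Many demands may have their ends in different slices. In an optimal solution they fall into few connectivity classes, but guessing the class of each demand takes too long. We show that a slightly more expensive solution has an assignment that can be decoded from a short string.

**Dynamic-programming and combining step.** We guess small graphs that record the connectivity supplied by each slice, solve the slices recursively, and take the union.

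Several ingredients come from earlier work. Our basic separator adapts the arguments of Alon, Seymour and Thomas [1] and Plotkin, Rao and Smith [23]. Cheap separators were used for approximation schemes in minor-free graphs in [13, 17]. Merging classes to make a partition guessable is an idea of Bateni, Hajiaghayi and Marx [4] for Steiner forest. We also use region growing [3, 21], multiplicative weights [2], the Chuzhoy–Khanna reduction [12], and the cut-covering theorem of Kratsch and Wahlström [20].

## 2 Preliminaries

We solve a common generalization of the two problems. Every edge and vertex has a capacity in $\{1,\dots,k\}$. A demand $(s,t,r)$ asks for $r$ paths that respect all capacities except those of $s$ and $t$. In VC-SNDP all capacities are 1. In EC-SNDP edges have capacity 1 and vertices have capacity $k$.

Subdivide every edge by a vertex that takes over its cost and capacity. This creates no $K_h$ minor. From now on $G$ has $n$ vertices, only vertices have costs and capacities, and a solution is a vertex set. We call the instances arising from EC-SNDP the *edge case*. There, a vertex of capacity below $k$ has at most two neighbors, each of capacity $k$.

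Guess the largest cost $c_{\max}$ in an optimal solution and delete all more expensive vertices. If $c_{\max}=0$, take every remaining vertex. Otherwise replace $c(v)$ by $\lfloor nc(v)/(\epsilon c_{\max})\rfloor+1$, which loses a factor of at most $1+\epsilon$. So we assume that costs are integers between 1 and $n/\epsilon+1$. Set
$$\ell=\lceil\log_2 n\rceil+2,\qquad D=6\ell,\qquad m=k\ell,\qquad \eta_0=1/(14D^2).$$

We write $\mathrm{poly}(x)$ for a polynomial in $x,h,k,\ell,1/\epsilon$. An object is *described by $b$ bits*, given some data, if a fixed polynomial-time algorithm computes it from the input instance, that data, and a string of $b$ bits.

A *cut* of a graph $J$ is a partition $(L,X,R)$ of $V(J)$, with possibly empty parts, such that no edge joins $L$ and $R$. Its *value* is the total capacity of $X$. For $r\le k$, two vertices $s,t$ of capacity $k$ are *$r$-connected* if no cut of value below $r$ has $s\in L$ and $t\in R$. This is an equivalence relation, whose classes we call *$r$-classes*. By Menger's theorem, it holds exactly when there are $r$ paths from $s$ to $t$ that respect the capacities.

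To *merge* a nonempty vertex set is to identify it to one vertex of capacity $k$. The old names then refer to the new vertex. A graph $J'$ *dominates* $J$ on a set $M$ of common vertices if, for each cut of $J'$ of value below $k$, some cut of $J$ induces the same partition of $M$ and has no larger value. Domination is transitive. Vertices of $M$ that are $r$-connected in $J$ are also $r$-connected in $J'$.

**Observation 1.** *If $J'$ arises from $J$ by adding vertices, adding edges and merging, then $J'$ dominates $J$ on $V(J)$.*

**Observation 2.** *Let $J'$ dominate $J$ on $M$. Let $K$ meet both graphs in the same subset of $M$, on which all three have the same capacities. Then $J'\cup K$ dominates $J\cup K$ on $M\cup V(K)$.*

For the first observation, pull the cut back to $J$. For the second, replace the part of the cut in $J'$ and keep the rest.

We use the following cut-covering theorem [20]. For every graph and every vertex set $W$, there is a set $Y$ of $O(|W|^3)$ vertices with this property: for all $S,T,X\subseteq W$, the set $Y$ contains a minimum $S$–$T$ vertex separator of the graph with $X$ deleted. Separators may meet $S$ and $T$.

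**Lemma 3.** *For every graph $J$ and $M\subseteq V(J)$, there is a graph with $O(k^3|M|^3)$ vertices that contains $M$, with the same capacities, and both dominates and is dominated by $J$ on $M$.*

We call this graph a *substitute* for $J$ on $M$.

*Proof.* Replace each vertex of $M$ by $k$ twins and each other vertex by as many twins as its capacity. Apply the cut-covering theorem with $W$ the set of twins of $M$. Let $Y'$ consist of $M$ and the vertices of $J$ that have a twin in $Y$.

A minimum separator between unions of twin classes contains all twins of a vertex or none. If it has fewer than $k$ vertices, it contains no twin of $M$. So whenever a partition of $M$ extends to a cut of value below $k$, it has a minimum extension with $X\subseteq Y'$.

Form a graph on $Y'$ by joining two vertices when $J$ has a path between them with no internal vertex in $Y'$. Its cuts are exactly the restrictions of the cuts of $J$ with $X\subseteq Y'$. ∎

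**Lemma 4.** *Let $A_1,A_2,Q$ be disjoint vertex sets of a graph $J$, with all neighbors of $A_i$ in $A_i\cup Q$. Let $(s_1,t_1),\dots,(s_p,t_p)\in A_1\times A_2$ be $r$-connected pairs from distinct $r$-classes. Then $p\le |Q|^r$. If every vertex of $Q$ with a neighbor in $A_1\cup A_2$ has capacity $k$, then $p\le2|Q|$.*

*Proof.* For each pair, take $r$ paths that respect the capacities, and record one vertex of $Q$ from each path. Suppose that pairs $a\ne b$ record the same sequence. Some cut of value below $r$ has $s_a,t_a\in L$ and $s_b,t_b\in R$. Consider the $i$th paths of the two pairs and their common recorded vertex.

- If that vertex is in $R$, the path of pair $a$ meets $X$ twice.
- If it is in $L$, the path of pair $b$ meets $X$ twice.
- If it is in $X$, both paths meet $X$.

Summing over $i$ shows that twice the value of the cut is at least $2r$, a contradiction. This proves the first bound.

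For the second, subdivide all edges by vertices of capacity $k$, which does not affect $r$-connectivity. Let $Q^*$ be the vertices of $Q$ of capacity $k$, and let $Y$ consist of $Q^*$ and all $s_a,t_a$. For $S\subseteq Y$, let $f(S)$ be the least value of a cut with $S\subseteq L$ and $Y\setminus S\subseteq R$. This function is symmetric and submodular, so it has a Gomory–Hu tree [16]. That is, there is a tree on $Y$ in which each edge $uv$ defines a split that minimizes $f$ among the splits separating $u$ from $v$.

Contract the tree edges of value at least $r$. The nodes are now the $r$-classes within $Y$, and at least half of them have degree at most two. If $p>2|Q|$, one such node avoids $Q^*$ and therefore equals some $\{s_a,t_a\}$. Symmetry and submodularity give $f(\{s_a,t_a\})<2r$.

A cut attaining this value separates $s_a$ from $Q^*$, and hence from $t_a$, using only $A_1$ and the subdivision vertices next to $A_1$. It spends capacity at least $r$ there. The same holds for $A_2$, so its value is at least $2r$, a contradiction. ∎

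## 3 Slicing a minor-free graph

We begin with a single separator.

**Lemma 5.** *Given $U\subseteq V(G)$, functions $\lambda,\nu:U\to\mathbb Q_{>0}$ and $\rho>0$, one can find in polynomial time sets $Z,C\subseteq U$ such that:*

1. *every component of $G[U\setminus(Z\cup C)]$ has at most $|U|/2$ vertices;*
2. *$G[Z]$ has fewer than $h$ components, and $\lambda(Z)\le h^2\rho$;*
3. *$\nu(C)\le(4\ell/\rho)\sum_{v\in U}\nu(v)\lambda(v)$.*

*Proof.* Write $\mathrm{vol}(S)=\sum_{v\in S}\nu(v)\lambda(v)$ and $\Phi=\mathrm{vol}(U)$. We maintain $C$ and a collection of disjoint, pairwise adjacent, connected sets with union $Z$. Both start empty. The collection always has fewer than $h$ members, since $G$ has no $K_h$ minor.

While $G[U\setminus(Z\cup C)]$ has a component $K$ with more than $|U|/2$ vertices, proceed as follows. Drop the members that have no neighbor in $K$. Afterwards $K$ is still a component. Fix $v\in K$, and let $d(u)$ be the least $\lambda$-weight of a $v$–$u$ path in $G[K]$, counting both ends.

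If $d(u)\le\rho$ throughout $K$, add a new member consisting of $v$ and a shortest path to a neighbor of each present member. Its $\lambda$-weight is at most $h\rho$.

Otherwise, for $\theta\in[0,\rho]$ define
$$K^-_\theta=\{u\in K:d(u)\le\theta\},\qquad K^+_\theta=\{u\in K:d(u)-\lambda(u)>\theta\},$$
and let $C_\theta$ be the rest of $K$. The sets $K^-_\theta$ and $K^+_\theta$ are proper subsets of $K$, and no edge joins them. We add to $C$ a set $C_\theta$ with
$$\nu(C_\theta)\le\frac{2\ell}{\rho}\Big(\frac\Phi n+\min\{\mathrm{vol}(K\setminus K^-_\theta),\ \mathrm{vol}(K\setminus K^+_\theta)\}\Big).\tag{1}$$

To see that one exists, note that
$$\int_0^\theta\nu(C_x)\,dx\le\mathrm{vol}(K\setminus K_\theta^+),\qquad \int_\theta^\rho\nu(C_x)\,dx\le\mathrm{vol}(K\setminus K_\theta^-).$$
Suppose that the integral over $[0,\rho/2]$ is at most the integral over $[\rho/2,\rho]$. The other case is symmetric. If (1) fails on all of $[0,\rho/2]$, then $f(\theta)=\Phi/n+\int_0^\theta\nu(C_x)\,dx$ satisfies $f'>(2\ell/\rho)f$ almost everywhere there. This gives $f(\rho/2)\ge e^\ell\Phi/n>2\Phi$, which is impossible. Only $O(n)$ thresholds need to be tried.

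Each step shrinks $K$, so there are at most $n$ steps. The minimum in (1) is at most the volume that leaves $K$ in that step. Summing (1) proves item 3. ∎

A *slicing* of $U$ consists of:

- a set $C\subseteq U$ and a tuple $\mathcal Z=(Z^1,\dots,Z^m)$ of subsets of $U$;
- sets $U_1,U_2\subseteq U\setminus C$, each of size at most $7|U|/8$;
- for each $j$, a partition of $U\setminus(C\cup Z^j)$ into $A_1^j\subseteq U_1$ and $A_2^j\subseteq U_2$, with no edge between the parts.

We control how often a vertex occurs in $\mathcal Z$ by a potential. For positive vertex weights $\mu$, put
$$\mu_{\mathcal Z}(v)=\mu(v)\,2^{|\{j\,:\,v\in Z^j\}|}.$$

**Lemma 6.** *Let $F\subseteq U$, let $\mu$ be positive weights, and let $\eta\le\eta_0$ be the reciprocal of an integer. There is a slicing of $U$ such that, with $P=C\cap F$:*

*(a) $c(F\cap U_1\cap U_2)\le\eta c(F)$ and $c(\bigcup_jZ^j)\le\eta c(F)$;*

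*(b) $\mu(U_1\cap U_2)\le\eta\mu(U)$ and $\mu_{\mathcal Z}(U)\le(1+\eta)\mu(U)$;*

*(c) for each $j$, $|P|$ plus the number of components of $G[Z^j]$ is at most a bound $q(\eta)=\mathrm{poly}(1/\eta)$;*

*(d) in the edge case, no vertex of $P$ of capacity below $k$ has a neighbor in $U_1\cup U_2$.*

*Given $U$, the slicing and $P$ are described by $\mathrm{poly}(1/\eta)$ bits.*

*Proof.* If $|U|\le1$ or $F=\emptyset$, take $C=U$ and all other sets empty. Otherwise put
$$\Delta=\frac1{5\ell},\quad\sigma=\frac{\eta\Delta}2,\quad g=\Big\lceil\frac{\ln(4mn^2)}\sigma\Big\rceil,\quad\rho=\frac{\eta}{24h^2mg},\quad\kappa=\frac{4\ell}\rho,\quad T=\frac{n\ell}\rho.$$

**A list of separators.** Start with weights $w=\nu=1$ on $U$. In round $i=1,\dots,T$, apply Lemma 5 to $\nu$ and
$$\lambda_i(v)=\min\{1,c(v)/c(F)\}+w(v)/w(U),$$
obtaining $(Z_i,C_i)$. Then double $w$ on $Z_i$, and multiply each $\nu(v)$ by
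$$1+\frac{\mathbf 1[v\in C_i]-\kappa\lambda_i(v)}{4\kappa}.$$
This factor is at least $1/2$. The list depends on $F$ only through the number $c(F)$.

Since $\lambda_i(Z_i)\le h^2\rho<1$, we have $c(Z_i)\le h^2\rho\,c(F)$. Also, $w(U)$ grows by a factor of at most $1+h^2\rho$ per round. So each vertex belongs to at most $\log_2n+2h^2\rho T\le3h^2\rho T$ of the sets $Z_i$.

By Lemma 5, $\nu(U)$ never increases, so $\nu(v)\le n$ at the end. The inequality $\ln(1+x-y)\ge x/2-2y$ for $x,y\in[0,1/2]$ now gives
$$|\{i:v\in C_i\}|\le4\kappa\sum_i\lambda_i(v)+8\kappa\ln n.$$
Sum over $v\in F$ and use $\lambda_i(F)\le2$. The average of $|C_i\cap F|$ over the list is at most $16\kappa$.

**Two distant sets.** For $u\ne v$, let $\delta(u,v)$ be the fraction of rounds in which no component of $G[U\setminus(Z_i\cup C_i)]$ contains both vertices. With $\delta(u,u)=0$, this is a pseudometric. Write $B(u,x)$ for its closed balls.

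Every ball $B(u,1/5)$ has at most $5|U|/8$ vertices. This is clear if it is a singleton. Otherwise, each of its vertices lies in the component of $u$ in at least $4/5$ of the rounds, and that component has at most $|U|/2$ vertices.

Start with $S=S^+=\emptyset$. While $|S^+|<|U|/4$, choose $u\notin S^+$ and an integer $0\le a<\ell$ with
$$|B(u,(a+1)\Delta)\setminus S^+|\le2\,|B(u,a\Delta)\setminus S^+|.$$
Such an integer exists because $2^\ell>n$. Add $B(u,a\Delta)\setminus S^+$ to $S$, and then add $B(u,(a+1)\Delta)$ to $S^+$. At the end, $|S|\ge|S^+|/2\ge|U|/8$ and $|S^+|\le7|U|/8$. Moreover, $S^+$ contains every vertex within distance $\Delta$ of $S$.

**The sets $Z^j$.** For each $j$, sample $g$ rounds, all uniformly and independently. Let $Z^j$ be the union of their sets $Z_i$, and let $C$ be the union of all $mg$ sampled sets $C_i$. The second bound in (a) always holds. Each of the following statements fails with probability at most $1/4$.

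- For all $j$, every component of $G[U\setminus(C\cup Z^j)]$ has $\delta$-diameter at most $\sigma$. Indeed, for a fixed $j$, a pair at larger distance stays together with probability at most $(1-\sigma)^g\le1/(4mn^2)$.
- $|C\cap F|\le64\kappa mg$, by Markov's inequality.
- $\mu_{\mathcal Z}(U)-\mu(U)\le\eta\mu(U)$. Indeed, the left side is nonnegative and has expectation at most $((1+3h^2\rho)^{mg}-1)\mu(U)\le\eta\mu(U)/4$.

Fix samples for which all three hold. Each $G[Z^j]$ has at most $hg$ components, so (c) follows.

**The two sides.** Consider the $2/\eta$ disjoint sets $\{v:\theta<\delta(S,v)\le\theta+\sigma\}$, for $\theta=0,\sigma,\dots,\Delta-\sigma$. By averaging, one of them carries at most an $\eta$ fraction of both $c(F)$ and $\mu(U)$. For this $\theta$ put
$$U_1=\{v\in U\setminus C:\delta(S,v)\le\theta+\sigma\},\qquad U_2=\{v\in U\setminus C:\delta(S,v)>\theta\}.$$
These sets are small enough, because $U_1\subseteq S^+$ and $U_2\cap S=\emptyset$.

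Put a component of $G[U\setminus(C\cup Z^j)]$ in $A_1^j$ if it has a vertex within distance $\theta$ of $S$, and in $A_2^j$ otherwise. The diameter bound gives $A_i^j\subseteq U_i$. This proves (a) and (b).

In the edge case, take each vertex of $C\cap F$ of capacity below $k$ and move its neighbors in $U$ into $C$. Remove them from the sets $U_i$ and $A_i^j$. This gives (d) and at most triples $|P|$.

The description consists of $\eta$, $c(F)$, the sampled rounds, $\theta$ and $P$. ∎

A vertex can belong to both $U_1$ and $U_2$, so we must also bound its occurrences across a whole recursion. For $0\le d\le D$, call a tuple $\mathcal Z$ of subsets of $U$ *$d$-light for $\mu$ on $U$* if
$$\mu_{\mathcal Z}(U)\le\big(1+2(D-d)\eta_0\big)\mu(U).$$

**Lemma 7.** *(i) Let a slicing with tuple $\mathcal Z$ satisfy Lemma 6(b). Let $\mathcal Z_1$ be $(d+1)$-light for $\mu_{\mathcal Z}$ on $U_1$, and let $\mathcal Z_2$ be $(d+1)$-light for $(\mu_{\mathcal Z})_{\mathcal Z_1}$ on $U_2$. Then the coordinatewise union of the three tuples is $d$-light for $\mu$ on $U$.*

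*(ii) If $\mathcal Z$ is $0$-light for unit weights, then every set of fewer than $k$ vertices is disjoint from some $Z^j$.*

*Proof.* (i) Scale so that $\mu(U)=1$, and put $\alpha=2(D-d-1)\eta_0$. The three tuples successively increase the total weight by amounts
$$x_0\le\eta_0,\qquad x_1\le\alpha(\mu(U_1)+x_0)\le2\alpha,\qquad x_2\le\alpha(\mu(U_2)+x_0+x_1).$$
Their sum is at most $\alpha+\eta_0+3\alpha\eta_0+2\alpha^2\le\alpha+2\eta_0$. The increase caused by their union is no larger.

(ii) The total weight is at most $2n$, so each vertex lies in at most $\ell$ of the $m=k\ell$ sets. ∎

A *piece over $U$* is a graph $H$ with a set $Q$ of *boundary* vertices, disjoint from $U$. Its other, *inner*, vertices form a subset of $U$ and induce the same graph as in $G$, possibly with larger capacities. For $F\subseteq U$, let $H[F]$ be the subgraph induced by $Q$ and the inner vertices in $F$.

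A slicing of $U$, a set $P\subseteq C$ and an index $j$ divide $H$ into two *slices*, as follows.

1. For each component of $G[Z^j]$, merge the inner vertices it contains into a new boundary vertex.
2. Among the remaining inner vertices, move those of $P$ to the boundary and delete those of $C\setminus P$.
3. Let $\widehat Q$ be the enlarged boundary. The slice $H_i$ is induced by $\widehat Q$ and the inner vertices in $A_i^j$.

Each $H_i$ is a piece over $U_i$, and the two slices meet exactly in $\widehat Q$. If $P=C\cap F$, then $H_1[F\cap U_1]\cup H_2[F\cap U_2]$ dominates $H[F]$ on all its vertices, by Observation 1.

## 4 Representatives for connectivity classes

The next lemma assigns arbitrarily many vertices to a few representatives, using a short description. The assignment may be wrong for the given solution, but a cheap addition makes it right.

**Lemma 8.** *Let $H$ be a piece over $U$ with boundary $Q$, and let $O$ be a graph that meets $H$ in $Q$. Let $F\subseteq U$, let $\Gamma\subseteq F$ be a nonempty set of inner vertices of capacity $k$, let $r\le k$, and let $1/\gamma$ be a positive integer. There are a set $F'$ with $F\subseteq F'\subseteq U$ and $c(F')\le(1+\gamma)c(F)$, and a partial map $\mathrm{rep}:V(H)\to\Gamma$, such that:*

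1. *if $s\in V(H)$ is $r$-connected in $H[F]\cup O$ to some vertex of $\Gamma$, then $\mathrm{rep}(s)$ is defined and is $r$-connected to $s$ in $H[F']\cup O$;*
2. *given $H$, the map is described by $\mathrm{poly}(|Q|+|\Gamma|+1/\gamma)$ bits.*

*Proof.* We may assume that $U$ is the set of inner vertices. Put $\eta=\gamma\eta_0$ and $\tau=\gamma c(F)/(2mk|\Gamma|^2)$.

**Dividing into cheap parts.** Starting with $U$, apply Lemma 6 recursively to each set $U'$ and its subset $F\cap U'$. Stop when $c(F\cap U')\le\tau$. The depth is at most $D$, because $(7/8)^Dn<1$. Begin with unit weights and pass them through the recursion in depth-first order, as in Lemma 7(i). Let $Z^j$ now denote the union of the $j$th sets over all these slicings, and let $B=\bigcup_jZ^j$. The resulting tuple is $0$-light.

At each depth, the costs $c(F\cap U')$ sum to at most $(1+\eta)^Dc(F)\le2c(F)$. So there are at most $2Dc(F)/\tau$ slicings, and $c(B)\le2D\eta c(F)\le\gamma c(F)/2$.

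For each $j$, divide $H$ along this recursion using index $j$, and let $H^j$ be the union of the final slices. It arises from $H$ by deleting vertices outside $F$ and merging sets that each lie in one component of $G[Z^j]$. Give $H^j$ the boundary $Q^j$ consisting of $\Gamma$ and the boundaries of all its slices. Its other vertices are partitioned into sets $V_a^j$, one per leaf $a$ of the recursion. No edge joins two of these sets, and $c(F\cap V_a^j)\le\tau$.

**The map.** Let $K_a^j$ be the union of $H^j[V_a^j]$ and a substitute for $O\cup H^j[F\setminus V_a^j]$ on $Q^j$. Charge $c(v)$ for each unit of flow through $v\in V_a^j$, and nothing elsewhere.

Call $u\in\Gamma$ a *candidate* for $s$ if, for every $j$, some $K_a^j$ has an $s$–$u$ flow of value $r$ and cost at most $k\tau$. Here $s$ must lie in $V_a^j\cup Q^j$, and the flow is trivial if $s$ and $u$ have been merged. Let $\mathrm{rep}(s)$ be the first candidate in a fixed order.

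The map is computed by minimum-cost flows from $r$, $\tau$, $\Gamma$, the slicings and the substitutes. This proves item 2.

**True representatives are candidates.** Suppose that $s$ is $r$-connected to $u\in\Gamma$ in $H[F]\cup O$. Fix $j$ and a leaf $a$ with $s\in V_a^j\cup Q^j$. By Observations 1 and 2, the two vertices are $r$-connected in $K_a^j-(V_a^j\setminus F)$. A flow on $r$ paths there costs at most $k\tau$. So $u$ is a candidate, and $\mathrm{rep}(s)$ is defined.

**Candidates are cheap to reach.** Let $u'$ be any candidate for $s$. Choose the $m$ witnessing flows to be integral, and let $Y$ be the set of charged vertices that they use. Then $c(Y)\le mk\tau$. By Observations 1 and 2, $s$ and $u'$ are $r$-connected in $H^j[F\cup Y]\cup O$ for every $j$.

They are therefore $r$-connected in $H[F\cup B\cup Y]\cup O$. Otherwise, take a separating cut $(L,X,R)$ of value below $r$. By Lemma 7(ii), $X$ misses some $Z^j$. Each component of $G[Z^j]$ then lies wholly in $L$ or wholly in $R$. So the cut induces a separating cut of $H^j[F\cup Y]\cup O$ of no larger value, a contradiction.

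**Correcting the map.** For each vertex $s$ in item 1, fix $u(s)\in\Gamma$ that is $r$-connected to $s$ in $H[F]\cup O$. For each ordered pair $(u(s),\mathrm{rep}(s))$ that occurs, choose one such $s$ and its set $Y$ for the candidate $\mathrm{rep}(s)$. Let $F'$ be the union of $F$, $B$ and these sets. The added cost is at most
$$\gamma c(F)/2+|\Gamma|^2mk\tau=\gamma c(F).$$
By transitivity, the two members of every occurring pair are $r$-connected in $H[F']\cup O$. A second use of transitivity gives item 1 for every $s$. ∎

## 5 QPTAS for EC-SNDP and VC-SNDP

Following Chuzhoy and Khanna [12], we first arrange that the ends of demands have capacity $k$. Number the vertices from 1 to $n$. For each of the first $2k\ell$ primes $\pi$ and each pair of residues $a,b$, take the set of vertices congruent to $a$ or $b$ modulo $\pi$. Call this family $\mathcal T$. Its size is polynomial in $k\ell$.

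If $|X|<k$ and $s,t\notin X$, then some $T\in\mathcal T$ contains $s,t$ and misses $X$. Indeed, $\prod_{x\in X}|x-s|\,|x-t|$ has fewer than $2k\ell$ distinct prime factors.

Put $N=m|\mathcal T|$, $\eta=\epsilon\eta_0$ and $q=q(\eta)$. Put $p=2Dq$ in the edge case and $p=(Dq)^k$ otherwise.

A *subproblem of depth $d$* consists of a set $U$ with $|U|\le(7/8)^dn$ and $N$ *tests*. Each test has:

- an index $j\in\{1,\dots,m\}$ and a piece $H$ over $U$, whose boundary $Q$ has size at most $dq$;
- a set $M$ of *marked* vertices, with $Q\subseteq M\subseteq V(H)$ and $|M|\le d(q+kp)$;
- a graph $I$ containing $M$ and a graph $O$ meeting $H$ in $Q$, each with $O(k^3|M|^3)$ vertices;
- demands whose ends are vertices of $H$ of capacity $k$.

In the edge case, we also require that boundary vertices with inner neighbors have capacity $k$. The graph $I$ records the connectivity that the piece must supply, and $O$ records what it may assume about the rest of the network.

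For $Z\subseteq F\subseteq U$, let $H\langle F,Z\rangle$ arise from $H[F]$ by merging the inner vertices in each component of $G[Z]$. A *solution for weights $\mu$* is a set $F\subseteq U$ together with a tuple $\mathcal Z$ of subsets of $F$ that is $d$-light for $\mu$ on $U$. For every test, it must satisfy:

**(S1)** $H\langle F,Z^j\rangle$ contains $M$ and dominates $I$ on $M$.

**(S2)** For every demand $(s,t,r)$, both ends are present and $r$-connected in $H\langle F,Z^j\rangle\cup O$.

Its cost is $c(F)$. We call $F$ a *plain solution* if these conditions hold with all $Z^j$ empty. This does not depend on $\mu$.

**Lemma 9.** *Let $F$ be a plain solution of a subproblem of depth $d$ with $U\ne\emptyset$, and let $\mu$ be positive weights. There are a slicing of $U$ with tuple $\mathcal Z$, a set $P\subseteq U$, and subproblems of depth $d+1$ on $U_1$ and $U_2$ with the following properties, where $B=P\cup\bigcup_jZ^j$.*

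1. *Given the subproblem, all these objects are described by $\mathrm{poly}(p)$ bits.*
2. *The new subproblems have plain solutions $F_1,F_2$ with $c(B)+c(F_1)+c(F_2)\le(1+3\eta)c(F)$.*
3. *Let $(F_1',\mathcal Z_1)$ solve the first for $\mu_{\mathcal Z}$, and let $(F_2',\mathcal Z_2)$ solve the second for $(\mu_{\mathcal Z})_{\mathcal Z_1}$. Then $B\cup F_1'\cup F_2'$, with the coordinatewise union of the three tuples, solves the given subproblem for $\mu$.*

*Proof.* Take the slicing and $P$ from Lemma 6. In each test, divide $H$ into $H_1,H_2$ using the index of that test. The new boundary $\widehat Q$ has size at most $(d+1)q$. Lemma 6(d) maintains the extra condition of the edge case.

**Crossing demands.** Fix a test and a requirement $r$. A demand is *crossing* if neither slice contains both ends. Write it as $(s,t,r)$ with $s$ inner in $H_1$ and $t$ inner in $H_2$. All demands of the test hold in
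$$J=H_1[F\cap U_1]\cup H_2[F\cap U_2]\cup O.$$
By Lemma 4, the crossing demands of requirement $r$ lie in at most $p$ of the $r$-classes of $J$. Choose one crossing demand $(s_a,t_a,r)$ from each such class.

If there are any, apply Lemma 8 to the piece $H_1$, the outside graph $H_2[F\cap U_2]\cup O$, the set $F\cap U_1$, the representatives $\{s_a\}$, and $\gamma=\eta/(Nk)$. Do this for all tests and all $r$.

Let $F_1$ be $F\cap U_1$ together with all the resulting additions, and let $F_2=F\cap U_2$. The additions cost at most $\eta c(F)$. Since $P$ misses $U_1\cup U_2$, Lemma 6(a) gives the inequality in item 2.

**The new tests.** Each old test gives one test in each new subproblem $i=1,2$, with the same index and the piece $H_i$.

- Its marked set $M_i$ consists of $\widehat Q$, the vertices of $M$ in $H_i$, and the ends of the chosen crossing demands in $H_i$.
- Its graph $I_i$ is a substitute for $H_i[F_i]$ on $M_i$.
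- Its graph $O_i$ is a substitute for $H_{3-i}[F_{3-i}]\cup O$ on $\widehat Q$.

Give each noncrossing demand to a slice that contains both ends. For a crossing demand $(s,t,r)$ with $\mathrm{rep}(s)=s_a$, give $(s,s_a,r)$ to the first slice and $(t,t_a,r)$ to the second. The size bounds for depth $d+1$ hold, and Lemmas 3, 6 and 8 prove item 1.

Every new demand holds in
$$J^*=H_1[F_1]\cup H_2[F_2]\cup O.$$
For inherited demands this follows from $J\subseteq J^*$. For $(s,s_a,r)$ it follows from Lemma 8. For $(t,t_a,r)$, use transitivity along $t,s,s_a,t_a$. By Observation 2, $F_i$ satisfies (S2), and it satisfies (S1) by the choice of $I_i$. This completes item 2.

**Combining solutions.** Lemma 7(i) gives the lightness required in item 3. Fix an old test with index $j$, and write $H_i'=H_i\langle F_i',Z_i^j\rangle$. The graph
$$H\langle B\cup F_1'\cup F_2',\ Z^j\cup Z_1^j\cup Z_2^j\rangle$$
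arises from $H_1'\cup H_2'$ by adding vertices, adding edges and merging. By Observation 1, it suffices to check (S1) and (S2) for $H_1'\cup H_2'$.

On $M_i$, the graph $H_i'$ dominates $I_i$ and hence $H_i[F_i]$. Two applications of Observation 2 show that $H_1'\cup H_2'$ dominates $H_1[F_1]\cup H_2[F_2]$ on $M_1\cup M_2$. On $M$, the latter graph dominates $H[F]$, which dominates $I$. This proves (S1).

Put $J'=H_1'\cup H_2'\cup O$. It dominates $J^*$ on $M_1\cup M_2$, so every chosen crossing demand holds in $J'$. Also, $H_{3-i}'\cup O$ dominates $O_i$ on $\widehat Q$. By Observation 2, every demand of either new test holds in $J'$. This covers the noncrossing demands. The crossing demands follow by transitivity along $s,s_a,t_a,t$, which proves (S2). ∎

*Proof of Theorems 1 and 2.* The algorithm is a recursive procedure that takes a subproblem and weights $\mu$. If $U=\emptyset$, it returns the empty solution if that is valid, and otherwise reports failure.

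If $U\neq\emptyset$, it decodes every string of the length allowed by Lemma 9, and discards strings that do not yield two subproblems of the next depth. For each remaining string, it solves the two subproblems in order, passing the weights as in item 3. It combines the answers and checks whether the result is a solution. It returns the cheapest solution found, or reports failure if there is none.

By Lemma 9 and downward induction on $d$, the following holds for all weights. If a subproblem of depth $d$ has a plain solution $F$, the procedure returns a solution of cost at most $(1+3\eta)^{D-d}c(F)$. The induction starts because $U$ is empty at depth $D$.

Call the procedure with unit weights on the following subproblem of depth 0. Let $U=V(G)$, with one test for each $T\in\mathcal T$ and each index $j$. Its piece is $G$ with the capacities of $T$ raised to $k$. Its $Q,M,I,O$ are empty, and its demands are the input demands with both ends in $T$. An optimal network is a plain solution, so the returned solution $(F,\mathcal Z)$ has
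$$c(F)\le(1+3\eta)^D\,\mathrm{OPT}\le(1+\epsilon)\,\mathrm{OPT}.$$

By (S2), $F$ contains the ends of all input demands. Suppose that $G[F]$ violates a demand $(s,t,r)$. Then it has a cut $(L,X,R)$ of value below $r$ with $s\in L$ and $t\in R$. Choose $T\in\mathcal T$ containing $s,t$ and missing $X$. By Lemma 7(ii), choose $j$ with $Z^j\cap X=\emptyset$. Each component of $G[Z^j]$ lies on one side of the cut. The cut therefore survives, with the same value, in the graph $H\langle F,Z^j\rangle$ of test $(T,j)$. This contradicts (S2), so $F$ is feasible. Running the algorithm with $\epsilon/3$ in place of $\epsilon$ absorbs the loss from rounding the costs.

It remains to bound the time. Condition (S1) is checked by computing minimum cuts for each of the $3^{|M|}$ partitions of $M$, and (S2) by maximum flows. Each call thus does $2^{\mathrm{poly}(p)}$ work and makes $2^{\mathrm{poly}(p)}$ recursive calls. The depth is at most $D=O(\log n)$, so the total time is $2^{\mathrm{poly}(p)}$. Taking $p=2Dq$ gives Theorem 1, and taking $p=(Dq)^k$ gives Theorem 2. ∎
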